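\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\begin{center}
\textbf{Existence and Nonexistence of Large Solutions for the Higher Dimensional $H$-System}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This paper concerns the Dirichlet problem
\[
\begin{cases}
-\operatorname{div}(|\nabla u|^{n-2}\nabla u)=n^{n/2}H\,\partial_1u\wedge\dots\wedge\partial_nu&\text{in }\Omega,\\
u=g&\text{on }\partial\Omega,
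\end{cases}
\]
where $\Omega\subset\R^n$ is a bounded Lipschitz domain, $u:\Omega\to\R^{n+1}$ and $H>0$. For $n=3$ we prove the analogue of Rellich's conjecture: every nonconstant boundary datum with $H|g|_\infty<1$ has at least two solutions. In the same dimension, the energy attains its minimum under any volume constraint. In high dimensions we prove a sharp isoperimetric inequality for a linear datum of rank one. It shows that the volume constrained problem can have no minimizer, and that there may be no second solution at or below the first level of noncompactness, whatever the value of $H$.
\end{abstract}

\section{Introduction}
Our subject is the Dirichlet problem for the $n$-dimensional $H$-system
\[
\leqno(P_H)\qquad\qquad
\begin{cases}
-\operatorname{div}(|\nabla u|^{n-2}\nabla u)=n^{n/2}H\,N(u)&\text{in }\Omega,\\
u=g&\text{on }\partial\Omega.
\end{cases}
\]
Here $\Omega\subset\R^n$ is a bounded Lipschitz domain, $H>0$ is a constant, and $g\in W^{1,n}\cap L^\infty(\Omega,\R^{n+1})$. The vector $N(u)=\partial_1u\wedge\dots\wedge\partial_nu$ is defined by
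\[
z\cdot N(u)=\det(z,\partial_1u,\dots,\partial_nu),\qquad z\in\R^{n+1}.
\]
One has $|N(u)|\le n^{-n/2}|\nabla u|^n$, with equality for conformal maps. A conformal solution parametrizes a hypersurface of constant mean curvature $H$.

Let $X=W^{1,n}_0(\Omega,\R^{n+1})$, with norm $\|v\|=|\nabla v|_n$, where $|\cdot|_p$ is the $L^p$ norm. A solution of $(P_H)$ is a map $u\in g+X$ which satisfies the system in the sense of distributions. The solutions are the critical points on $g+X$ of
\[
E_H(u)=D(u)-nHV(u),\qquad D(u)=n^{-n/2}\int_\Omega|\nabla u|^n,\qquad V(u)=\frac1{n+1}\int_\Omega u\cdot N(u).
\]
The meaning of the volume $V$ for unbounded maps is recalled in Section \ref{s2}.

The functional $E_H$ is conformally invariant, and it loses compactness when a sphere concentrates at a point. Let $\omega_k$ be the volume of the unit ball of $\R^k$. The round $n$-sphere enclosing the volume $|s|$ has area
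\[
\I(s)=(n+1)\,\omega_{n+1}^{1/(n+1)}|s|^{n/(n+1)},
\]
and the energy carried by a concentrating sphere of radius $1/H$ is
\begin{equation}\label{beta}
\beta_H:=\max_{s\ge0}\big(\I(s)-nHs\big)=\omega_{n+1}H^{-n}.
\end{equation}

For $n=2$ the following results are classical.
\begin{itemize}
\item Hildebrandt \cite{Hi} found a solution, called the small solution, when $H|g|_\infty\le1$. By a nonexistence result of Heinz \cite{He}, the constant $1$ cannot be increased.
\item Wente \cite{W1,W2} proved that, for nonconstant boundary values, $D$ has a minimizer with any prescribed volume.
\item Brezis and Coron \cite{BC} obtained a second, or large, solution for all nonconstant boundary values with $H|g|_\infty<1$. Together with its counterpart for Plateau's problem, this settled a conjecture of Rellich. See also the independent work of Struwe \cite{St} and Steffen \cite{Ste}, and \cite{FWZZ} for recent multi-bubble constructions.
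\end{itemize}
For $n\ge3$ the system is quasilinear and degenerate, and much less is known; see the survey \cite{SS}.
\begin{itemize}
\item Small solutions were constructed by Duzaar and Fuchs \cite{DF}, Mou and Yang \cite{MY}, and Duzaar and Grotowski \cite{DG}.
\item Mou and Yang \cite{MY} also stated the existence of a second solution when $H$ and the boundary values are sufficiently small. See Remark \ref{open} below.
\item Recent min-max results for the $n$-energy \cite{DL,MMS} concern $n$-harmonic maps into closed manifolds, and do not cover $(P_H)$.
\end{itemize}
To our knowledge, the existence of a second solution in the whole range $H|g|_\infty<1$ has been open for every $n\ge3$. Our first theorem settles the case $n=3$.

\begin{theorem}\label{T1}
Let $n=3$, let the trace of $g$ be nonconstant, and let $0<H|g|_\infty<1$. Then $(P_H)$ has a solution $u_0$ which is a local minimizer of $E_H$ and satisfies $|u_0|_\infty\le|g|_\infty$. It also has a solution $u_1\ne u_0$ with
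\[
E_H(u_1)<E_H(u_0)+\beta_H .
\]
\end{theorem}

In the plane, one adds a concentrated sphere to $u_0$ and expands the quadratic functional $D$. For $n\ge3$ this produces mixed terms which are not negligible where the two gradients have comparable size.

We follow instead the scheme used by Zhang \cite{Z} for the critical concave-convex fractional $p$-Laplace equation, which builds on truncations from \cite{MPSY}. There the mountain pass path has two parts. The first opens a small hole in the local minimizer, and the second inflates a truncated bubble inside the hole. The solution and the bubble occupy disjoint sets, so the energy of their sum need not be expanded on a common support.

In \cite{Z} the cost of the truncations is paid for by the concave term. Problem $(P_H)$ has no such term. The only gain is the energy of the two discarded pieces, and it has the same order as the cost of joining the remaining ones. We therefore have to compare constants. In Lemma \ref{neck} the cost of the junction is bounded by the length of a chord of the unit circle, while the gain corresponds to a diameter. The chord subtends an angle of at most
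\[
3\sqrt{6/5}\,\arccos(1/\sqrt3)=3.139\ldots<\pi ,
\]
which is just enough. The idea of attaching a sphere to a surface with a strict saving of energy goes back, for $n=2$, to Wente \cite{W1,W2}. No regularity theory is needed in our proofs.

\begin{remark}
Heinz's flux argument shows that the constant $1$ is the natural one also for $n=3$. Let $\Omega=B_1$ and $g(x)=(x,0)$. Suppose that $u\in C^2(\overline\Omega)$ solves $(P_H)$, and put $z=|\partial_\nu u|$. Multiplying the system by $x\cdot\nabla u$, and integrating its last component, we get respectively
\[
\int_{S^2}\sqrt{2+z^2}\,(1-z^2)=0,\qquad 4\sqrt3\,\pi H\le\int_{S^2}z\sqrt{2+z^2}.
\]
Since $\sqrt{2+z^2}\,\big(z+\frac23(1-z^2)\big)\le\sqrt3$, it follows that $H\le1$.
\end{remark}

The same construction extends Wente's theorem. For $K\in\R$ let
\[
m(K)=\inf\{D(u):u\in g+X,\ V(u)=K\}.
\]

\begin{theorem}\label{T2}
Let $n=3$ and let the trace of $g$ be nonconstant. Then $m(K)$ is attained for every $K\in\R$, and every minimizing sequence has a subsequence converging in $W^{1,3}$.
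\end{theorem}

One might expect these two theorems to hold in every dimension. Our last result shows that they do not. The map $g(x)=x_1e_1$ satisfies $N(g)=0$, so it solves $(P_H)$ for every $H$.

\begin{theorem}\label{T3}
Let $n\ge10^6$ and $g(x)=x_1e_1$.
\begin{itemize}
\item[(i)] Every $u\in g+X$ satisfies
\[
\int_\Omega|\nabla u|^n\ge|\Omega|+n^{n/2}\,\I(V(u))+\frac1{10}\int_\Omega|\nabla(u-g)|^2 .
\]
\item[(ii)] $m(K)=D(g)+\I(K)$, and this infimum is not attained for any $K\ne0$.
\item[(iii)] For every $H>0$, every solution $u\neq g$ of $(P_H)$ satisfies $E_H(u)>E_H(g)+\beta_H$.
\end{itemize}
\end{theorem}

We start from the convexity of $|F|^n$ at $F=\nabla g$. This gives a pointwise inequality which implies (i), apart from an error on the set where $\nabla u$ is large and has bounded distortion. A nearly isoperimetric hypersurface has little area in small balls, and this bounds the error on each dyadic level of $|u-g|$. The Dirichlet integral on the next lower level is larger by a factor of order $n^2$, which comes from the capacity of a ball. In high dimensions it absorbs the error.

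\begin{remark}\label{open}
The number $10^6$ has not been optimized, and we do not decide the cases $4\le n<10^6$. Theorem \ref{T3} does not exclude a second solution of higher energy. However, (iii) holds for arbitrarily small $H$. For these data, therefore, the multiplicity statement of \cite{MY} cannot be obtained from a mountain pass level below $E_H(g)+\beta_H$. No result of \cite{MY} is used here.
\end{remark}

Section \ref{s2} collects facts about the volume functional and spherical caps. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}.

\section{Notations and Preliminaries}\label{s2}
Unless stated otherwise, $n\ge3$ is arbitrary. The letter $C$ stands for positive constants which may change from line to line. For a matrix $F$, $|F|$ is the Euclidean norm, $|F|_{\rm op}$ is the operator norm, and $S(F)=|F|^{n-2}F$. We call $F$ conformal if $F^TF=\tau^2\mathrm{Id}$ with $\tau>0$. We write $D(u;U)=n^{-n/2}\int_U|\nabla u|^n$. For $BV$ functions and the relative perimeter $\Per(E;U)$ we refer to \cite{AFP}.

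\subsection{The volume functional}
The facts in this subsection are standard. We recall their proofs briefly.

\begin{lemma}\label{deg}
Let $u=L+v$, where $L:\R^n\to\R^{n+1}$ is linear of rank at most one and $v\in C_c^\infty(\R^n,\R^{n+1})$. Let $\mu$ be the image under $u$ of the measure $|N(u)|\,dx$. Then there is an integer valued $\theta\in BV(\R^{n+1})$ with bounded support such that
\[
|D\theta|\le\mu,\qquad\int_{\R^{n+1}}\theta=\frac1{n+1}\int_{\R^n}u\cdot N(u).
\]
\end{lemma}
\begin{proof}
Let $B$ be a ball containing $\supp v$, and let $h(t,x)=Lx+tv(x)$ on $Q=(0,1)\times B$. Put $\theta(y)=\sum_{h(z)=y}\operatorname{sgn}\det\nabla h(z)$. The map $h$ sends $\partial Q\setminus\{t=1\}$ into a line. Hence the area formula and Stokes' theorem give, for every smooth vector field $Y$,
\[
\int\theta\operatorname{div}Y=\int_Q(\operatorname{div}Y)(h)\det\nabla h=\int_BY(u)\cdot N(u).
\]
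This proves $|D\theta|\le\mu$. The choice $Y(y)=y/(n+1)$ gives the second assertion.
\end{proof}

Take $L=0$. Since $|\theta|\le|\theta|^{(n+1)/n}$, the sharp Sobolev inequality in $BV$ yields
\begin{equation}\label{iso}
\I(V(v))\le D(v),\qquad\text{equivalently}\qquad|V(v)|\le\gamma_nD(v)^{(n+1)/n},
\end{equation}
where $\gamma_n>0$ is defined by $\I(\gamma_n)=1$. Apply this on $\R^n$ to $v=(\varphi,h_1,\dots,h_n)$, after normalizing each component. We obtain
\[
\Big|\int_{\R^n}\varphi\det(\nabla h_1,\dots,\nabla h_n)\Big|\le C|\nabla\varphi|_n\prod_i|\nabla h_i|_n,\qquad\varphi,h_i\in C_c^\infty(\R^n).
\]

Let $N(f_1,\dots,f_n)$ be the symmetric $n$-linear form with $N(f,\dots,f)=N(f)$. Its components are linear combinations of Jacobians. By the last estimate and Sobolev extension,
\[
T(\varphi;f_1,\dots,f_n)=\int_\Omega\varphi\cdot N(f_1,\dots,f_n)
\]
extends from smooth maps to a bounded multilinear form on $X\times(W^{1,n})^n$. It is still given by the integral if $\varphi$ is bounded or if one of the $f_i$ is Lipschitz. Integration by parts and density show that $\varphi$ and $f_1$ can be exchanged when both belong to $X$, and that
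\begin{equation}\label{sym}
T(v;g,v,\dots,v)=\int_\Omega g\cdot N(v),\qquad v\in X.
\end{equation}
In the same way, for bounded $u\in W^{1,n}$ and bounded $v\in X$,
\begin{equation}\label{vol}
V(u+v)-V(u)=\int_0^1T(v;u+tv,\dots,u+tv)\,dt .
\end{equation}
Thus $V$ extends to a continuous polynomial on $X$ and on $g+X$. Both \eqref{iso} and \eqref{vol} remain valid, and $\langle V'(u),\varphi\rangle=T(\varphi;u,\dots,u)$. In particular $E_H$ is of class $C^1$, and its critical points are the solutions of $(P_H)$. We also recall that $u_j\wto u$ in $W^{1,n}$ implies $N(u_j)\to N(u)$ in distributions.

\begin{lemma}\label{weak}
Let $w_j\wto0$ in $X$.
\begin{itemize}
\item[(i)] If $f\in W^{1,n}$ is fixed and the $f_{i,j}$ are bounded in $W^{1,n}$, then $T(w_j;f,f_{2,j},\dots,f_{n,j})\to0$.
\item[(ii)] For $u\in g+X$ we have $V(u+w_j)=V(u)+V(w_j)+o(1)$.
\item[(iii)] Suppose that $n^{-n/2}|\nabla w_j|^ndx\wto\nu$ as measures on $\R^n$, and let $0\le\zeta\in C_c^\infty(\R^n)$. Then $(n+1)V(\zeta w_j)=T(\zeta^{n+1}w_j;w_j,\dots,w_j)$, and
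\[
\limsup_{j\to\infty}|V(\zeta w_j)|\le\gamma_n\,\nu(\supp\zeta)^{1/n}\int\zeta^{n+1}d\nu .
\]
\end{itemize}
\end{lemma}
\begin{proof}
If $f$ is Lipschitz, the expression in (i) is at most $C|\nabla f|_\infty|w_j|_n$ in absolute value, and $|w_j|_n\to0$. The general case follows by density. Expanding \eqref{vol} and using (i), we get (ii).

The identity in (iii) follows by density from the pointwise identity $\zeta w\cdot N(\zeta w)=\zeta^{n+1}w\cdot N(w)$. Since $D(\zeta w_j)\to\int\zeta^nd\nu$, the estimate follows from \eqref{iso} and H\"older's inequality.
\end{proof}

\subsection{Truncated spheres}
For $\lambda\in\R$ and $y\in\overline{B_1}\subset\R^n$, put
\[
c_\lambda(y)=\frac{\big((1+\lambda^2)y,\ \lambda(1-|y|^2)\big)}{1+\lambda^2|y|^2}.
\]
All these maps equal $(y,0)$ on $\partial B_1$, and $c_0$ parametrizes the flat unit disc. For $\lambda\neq0$, $c_\lambda$ is an inverse stereographic projection composed with similarities. It parametrizes conformally the spherical cap of height $\lambda$ over this disc. Let $s(\lambda)=\frac1{n+1}\int_{B_1}c_\lambda\cdot N(c_\lambda)$.

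\begin{lemma}\label{cap}
The function $s$ is a homeomorphism of $\R$ with $s(0)=0$, and
\[
D(c_\lambda;B_1)+\omega_n\le\I\big(|s(\lambda)|+\omega_{n+1}\big).
\]
\end{lemma}
\begin{proof}
Let $K_\lambda$ be the convex body bounded by the cap and the disc. The divergence theorem gives $|s(\lambda)|=|K_\lambda|$, which increases strictly from $0$ to $\infty$ with $|\lambda|$. Since $s$ is odd and continuous, it is a homeomorphism.

If $|\lambda|\le1$, then $K_\lambda$ lies in the unit ball. If $|\lambda|\ge1$, then $K_\lambda\cup K_{-1/\lambda}$ is a ball. In both cases $K_\lambda$ lies in a ball of volume at most $|K_\lambda|+\omega_{n+1}$. Its surface area is $D(c_\lambda;B_1)+\omega_n$, and surface area is monotone under inclusion of convex bodies.
\end{proof}

\subsection{Two variational results}
The first result is a special case of the theorem of Acerbi and Fusco \cite{AF}.

\begin{lemma}\label{lsc}
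Let $f(y,F)$ be continuous, quasiconvex in $F$, and such that $0\le f(y,F)\le C|F|^n$. Then $u\mapsto\int_\Omega f(u,\nabla u)$ is sequentially weakly lower semicontinuous on $W^{1,n}$.
\end{lemma}

The second is the mountain pass theorem \cite{AR}, with the limiting case due to Ghoussoub and Preiss \cite{GP}.

\begin{lemma}\label{mp}
Let $\Phi$ be a $C^1$ functional on a Banach space. Assume that $\Phi(x)\ge\Phi(x_0)$ for $\|x-x_0\|\le\rho_0$, where $\rho_0>0$, and that $\Phi(x_*)<\Phi(x_0)$. Let $c$ be the infimum of $\max\Phi\circ\gamma$ over all paths $\gamma$ from $x_0$ to $x_*$. Then there is a sequence with $\Phi(x_j)\to c$ and $\Phi'(x_j)\to0$. If $c=\Phi(x_0)$, it can be chosen so that $\|x_j-x_0\|\to\rho_0$.
\end{lemma}

\section{Proof of Theorem \ref{T1}}\label{s3}
We need a local minimizer $u_0$, a mountain pass path which stays below $E_H(u_0)+\beta_H$, and a description of Palais--Smale sequences. The assumption $n=3$ enters only through Lemma \ref{neck}.

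The existence of a small solution is known, as recalled in the introduction. The point of the next lemma is its minimality in the $W^{1,n}$ topology.

\begin{lemma}\label{small}
Let $R=|g|_\infty$ and $0<HR<1$. There are $u_0\in g+X$ and $\rho_0>0$ such that $|u_0|_\infty\le R$ and $E_H(u)\ge E_H(u_0)$ whenever $\|u-u_0\|\le\rho_0$. In particular $u_0$ solves $(P_H)$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the nearest point projection of $\R^{n+1}$ onto $\{|y|\le R\}$. The integrand
\[
n^{-n/2}|F|^n-\tfrac{nH}{n+1}\,\Pi(y)\cdot N(F)
\]
is polyconvex in $F$ and lies between two positive multiples of $|F|^n$. By Lemma \ref{lsc}, $E_H$ has a minimizer $u_0$ on $\{u\in g+X:|u|_\infty\le R\}$.

Fix $R<R_1<R_2<1/H$ and a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,R_1]$ and to $1$ on $[R_2,\infty)$. The map
\[
\Psi(y)=\chi(|y|)\big(|y|^{n+1}-R^{n+1}\big)_+^{1/(n+1)}\frac y{|y|}
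\]
is globally Lipschitz. Let $u\in g+X$ be bounded. Then $\Pi(u)\in g+X$ and $\Psi(u)\in X$. Put $d(u)=D(u)-D(\Pi(u))\ge0$.

On $\{|u|>R\}$ write $u=r\vartheta$ with $r=|u|$, and let $j=\vartheta\cdot N(\vartheta)$. On this set $u\cdot N(u)=r^{n+1}j$, and
\[
n^{-n/2}\big(|\nabla u|^n-|\nabla\Pi(u)|^n\big)\ge(r^n-R^n)\,n^{-n/2}|\nabla\vartheta|^n\ge(r^n-R^n)|j|.
\]
For $R\le r\le R_2$ we have $\frac n{n+1}(r^{n+1}-R^{n+1})\le R_2(r^n-R^n)$. Therefore
\[
n\big[V(u)-V(\Pi(u))-V(\Psi(u))\big]=\frac n{n+1}\int_{\{r>R\}}\big(1-\chi(r)^{n+1}\big)(r^{n+1}-R^{n+1})\,j\le R_2\,d(u).
\]
On $\{r>R_1\}$ we have $|\nabla\Pi(u)|\le(R/R_1)|\nabla u|$, so $D(\Psi(u))\le Cd(u)$. With \eqref{iso} and $E_H(\Pi(u))\ge E_H(u_0)$, this gives
\begin{equation}\label{locmin}
E_H(u)\ge E_H(u_0)+(1-HR_2)\,d(u)-Cd(u)^{(n+1)/n},
\end{equation}
where $C$ does not depend on $u$.

If $u\to u_0$ strongly, then $\Pi(u)\wto u_0$, so $d(u)\to0$ by the weak lower semicontinuity of $D$. Hence \eqref{locmin} proves the claim for bounded $u$. The general case follows by density.
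\end{proof}

Before a sphere can be attached, the map has to be made conformal and flat on a small ball. The following definition compares the cost of doing so with twice the area of the resulting disc.

\begin{definition}
A flattening of a matrix $A\in\R^{(n+1)\times n}$ consists of a Lipschitz map $w:\R^n\to\R^{n+1}$, a radius $b\in(0,1)$ and a conformal matrix $M$, such that $w(x)=Ax$ for $|x|\ge1$ and $w(x)=Mx$ for $|x|\le b$. Its gain is
\[
\Gamma=D(Ax;B_1)+2D(w;B_b)-D(w;B_1).
\]
\end{definition}

Every matrix has a flattening, obtained with a cut-off function. The issue is the sign of $\Gamma$.

\begin{lemma}\label{neck}
If $n=3$, every matrix $A\ne0$ has a flattening with $\Gamma>0$.
\end{lemma}
\begin{proof}
By homogeneity and the singular value decomposition, we may work with maps into $\R^3\subset\R^4$ and assume that $A=\operatorname{diag}(a)$, where $a_i\ge0$ and $|a|=1$. Let $\mathbf e=(1,1,1)/\sqrt3$. Since $a\cdot\mathbf e\ge1/\sqrt3$, we can write
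\[
a=\cos\alpha\,\mathbf e+\sin\alpha\,f,\qquad|f|=1,\quad f\perp\mathbf e,\quad0\le\alpha\le\arccos(1/\sqrt3).
\]
If $\alpha=0$, take $w(x)=Ax$ and $b=1/2$. From now on $\alpha>0$.

\medskip\noindent
{\bf Step 1.} {\it The energy of a junction.} Consider a regular smooth curve
\[
m=\varrho\,(\cos\phi\,\mathbf e+\sin\phi\,f),\qquad\varrho>0,
\]
going from $\mathbf e$ to $a$. Parametrize it by $t\in[-t_0,0]$ so that $|m'|=|m|$, that is,
\begin{equation}\label{param}
\varrho'^2+\varrho^2\phi'^2=\varrho^2 .
\end{equation}
Let $b=\exp(-t_0)$ and $M=b^{-1}\operatorname{diag}(\mathbf e)$. We obtain a flattening by setting
\[
w(x)=\operatorname{diag}\big(m(\log|x|)\big)\,\xi,\qquad\xi=x/|x|,\quad b\le|x|\le1 .
\]
On this annulus,
\[
Y:=|x|^2|\nabla w|^2=\varrho^2+\sum_id_i\xi_i^2,\qquad d_i=m_i'^2-m_i^2,\qquad\sum_id_i=0 .
\]
Denote the mean over $\xi\in S^2$ by $\langle\cdot\rangle$. We have $\langle\xi_i^2\rangle=\frac13$, $\langle\xi_i^4\rangle=\frac15$, and $\langle\xi_i^2\xi_k^2\rangle=\frac1{15}$ for $i\ne k$. Hence
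\[
\langle Y\rangle=\varrho^2,\qquad\langle Y^2\rangle=\varrho^4+\frac2{15}\sum_id_i^2 .
\]

The vectors $m'-m$ and $m'+m$ are orthogonal, and the product of their lengths is $2|m\wedge m'|=2\varrho^2|\phi'|$. Let $p,q$ be an orthonormal basis of the plane spanned by $\mathbf e$ and $f$, directed along these two vectors. Then
\[
|d_i|=2\varrho^2|\phi'|\,|p_iq_i|\le\varrho^2|\phi'|\,(p_i^2+q_i^2)=\varrho^2|\phi'|\,\big(\tfrac13+f_i^2\big).
\]
From $f_1+f_2+f_3=0$ and $|f|=1$ we get $\sum f_i^4=\frac12$. Thus $\sum(\frac13+f_i^2)^2=\frac32$, and $\langle Y^2\rangle\le\varrho^4(1+\phi'^2/5)$.

Put $\kappa=\sqrt{6/5}$ and $z=\varrho^3\exp(3\mathrm i\kappa\phi)\in\mathbb C$. By the Cauchy--Schwarz inequality and \eqref{param},
\[
\langle Y^{3/2}\rangle\le\langle Y\rangle^{1/2}\langle Y^2\rangle^{1/2}\le\varrho^2\big(\varrho'^2+\kappa^2\varrho^2\phi'^2\big)^{1/2}=\tfrac13|z'| .
\]
Consequently
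\begin{equation}\label{length}
\int_{B_1\setminus B_b}|\nabla w|^3=4\pi\int_{-t_0}^0\langle Y^{3/2}\rangle\,dt\le\omega_3\int_{-t_0}^0|z'|\,dt .
\end{equation}

\medskip\noindent
{\bf Step 2.} {\it Choice of the curve.} We have $\arccos(1/\sqrt3)=\frac\pi4+\frac12\arcsin\frac13$, and $\sin0.34>0.34-0.34^3/6>\frac13$. So $\alpha<0.9554$. Also $3\kappa=\sqrt{10.8}<3.287$. It follows that
\[
3\kappa\alpha<3.1405<\pi .
\]
Let $z$ run along the segment from $1$ to $\exp(3\mathrm i\kappa\alpha)$. This segment avoids the origin, and its argument goes from $0$ to $3\kappa\alpha$. So $\varrho=|z|^{1/3}$ and $\phi=\arg z/(3\kappa)$ define a curve to which Step 1 applies. The segment has length $2\sin(3\kappa\alpha/2)<2$. Since $\int_{B_1}|A|^3=\int_{B_b}|M|^3=\omega_3$, estimate \eqref{length} gives
\[
3^{3/2}\,\Gamma=2\omega_3-\int_{B_1\setminus B_b}|\nabla w|^3\ge2\omega_3\big(1-\sin(3\kappa\alpha/2)\big)>0.\qedhere
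\]
\end{proof}

We now open the hole and insert the truncated sphere. Call $x_0\in\Omega$ a Lebesgue point of $\nabla u$ if $r^{-n}\int_{B_r(x_0)}|\nabla u-\nabla u(x_0)|^n\to0$ as $r\to0$. Almost every point has this property.

\begin{proposition}\label{insert}
Let $u\in g+X$, let $x_0$ be a Lebesgue point of $\nabla u$, and let $\Gamma$ be the gain of a flattening of $A=\nabla u(x_0)$. For every small $r>0$ there is a continuous curve $\R\ni s\mapsto u_{r,s}\in g+X$ such that
\begin{equation}\label{ins}
V(u_{r,s})=V(u)+s,\qquad D(u_{r,s})\le D(u)+\I\big(|s|+Cr^{n+1}\big)-\big(\Gamma+o(1)\big)r^n .
\end{equation}
Here $C$ is independent of $r$ and $s$, and $o(1)\to0$ as $r\to0$, uniformly in $s$. Moreover, $\|u_{r,0}-u\|\to0$.
\end{proposition}
\begin{proof}
Let $(w,b,M)$ be the flattening, with $M^TM=\tau^2\mathrm{Id}$. Put $\varepsilon=\tau br$, so that $r^nD(w;B_b)=\omega_n\varepsilon^n$.

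\medskip\noindent
{\bf Step 1.} {\it The hole.} Let $p_r$ be the mean of $u$ on $B_{2r}(x_0)$, and let $U_r(y)=r^{-1}(u(x_0+ry)-p_r)$. By Poincar\'e's inequality, $U_r\to Ay$ in $W^{1,n}(B_2)$. Fix a smooth function $\eta$ which vanishes on $B_1$ and equals $1$ near $\partial B_2$. The map
\[
\widetilde U_r=w+\eta\,(U_r-Ay)
\]
equals $U_r$ near $\partial B_2$, equals $w$ on $B_1$, and tends to $w$ in $W^{1,n}(B_2)$. Define $\widetilde u_r(x)=p_r+r\widetilde U_r((x-x_0)/r)$ in $B_{2r}(x_0)$, and $\widetilde u_r=u$ elsewhere. Then
\begin{equation}\label{hole}
D(\widetilde u_r)=D(u)+2\omega_n\varepsilon^n-\big(\Gamma+o(1)\big)r^n,\qquad|V(\widetilde u_r)-V(u)|\le Cr^{n+1}.
\end{equation}
The first relation is the definition of $\Gamma$ after scaling. The second follows from \eqref{vol}, scaling, and the boundedness of $T$ on the domain $B_2$.

\medskip\noindent
{\bf Step 2.} {\it The sphere.} On $B_{br}(x_0)$ we have $\widetilde u_r(x)=p_r+\varepsilon Oc_0\big(\frac{x-x_0}{br}\big)$ for some $O\in SO(n+1)$. Replace $c_0$ by $c_\lambda$ in this formula, and keep $\widetilde u_r$ outside the ball. The new map belongs to $g+X$ and depends continuously on $\lambda$.

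By \eqref{vol}, the volume changes by $s'=\varepsilon^{n+1}s(\lambda)$. By Lemma \ref{cap}, $D$ changes by
\[
\varepsilon^n\big(D(c_\lambda;B_1)-\omega_n\big)\le\I\big(|s'|+\omega_{n+1}\varepsilon^{n+1}\big)-2\omega_n\varepsilon^n .
\]
Given $s$, choose $\lambda$ so that $s'=s+V(u)-V(\widetilde u_r)$, and call the resulting map $u_{r,s}$. Together with \eqref{hole}, this proves \eqref{ins}.

Finally, $u_{r,0}=u$ outside $B_{2r}(x_0)$, and $D(u_{r,0})\le D(u)+Cr^n$. Hence $D(u_{r,0};B_{2r}(x_0))\to0$, and so $\|u_{r,0}-u\|\to0$.
\end{proof}

The description of Palais--Smale sequences requires no smallness of $H$ or $g$.

\begin{proposition}\label{PS}
Let $u_j\in g+X$ satisfy $E_H(u_j)\to c$ and $E_H'(u_j)\to0$ in $X^*$. Then a subsequence converges weakly to a solution $u$ of $(P_H)$. Moreover, either the convergence is strong or $c\ge E_H(u)+\beta_H$.
\end{proposition}
\begin{proof}
We pass to subsequences without further mention.

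\medskip\noindent
{\bf Step 1.} {\it Boundedness.} Write $u_j=g+t_jz_j$ with $\|z_j\|=1$. Suppose that $t_j\to\infty$ and $z_j\wto z$. For $\varphi\in C_c^\infty(\Omega,\R^{n+1})$, divide the relation $\langle E_H'(u_j),\varphi\rangle\to0$ by $t_j^n$. This gives $\int\varphi\cdot N(u_j/t_j)\to0$, so $N(z)=0$ almost everywhere.

By \eqref{vol}, the part of degree $n$ of the polynomial $v\mapsto V(g+v)$ is $T(v;g,v,\dots,v)$. The part of degree $n+1$ cancels in the following combination:
\[
o(1)=t_j^{-n}\big[(n+1)E_H(u_j)-\langle E_H'(u_j),t_jz_j\rangle\big]=n^{-n/2}-nH\,T(z_j;g,z_j,\dots,z_j)+o(1).
\]
By the symmetry of $T$, Lemma \ref{weak}(i) and \eqref{sym}, we have $T(z_j;g,z_j,\dots,z_j)\to\int g\cdot N(z)=0$. This is a contradiction.

\medskip\noindent
{\bf Step 2.} {\it Convergence of the gradients.} Now $w_j=u_j-u\wto0$ for some $u\in g+X$. Let $\nu$ and $\zeta$ be as in Lemma \ref{weak}(iii). Test $E_H'(u_j)$ with $\zeta^{n+1}w_j$. Lemma \ref{weak} gives
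\[
n^{-n/2}\int_\Omega\zeta^{n+1}\big(S(\nabla u_j)-S(\nabla u)\big):\nabla w_j=(n+1)H\,V(\zeta w_j)+o(1).
\]
Since $(S(F)-S(F')):(F-F')\ge2^{2-n}|F-F'|^n$, we obtain
\[
\int\zeta^{n+1}d\nu\le C\,\nu(\supp\zeta)^{1/n}\int\zeta^{n+1}d\nu,\qquad C=C(n,H).
\]
Thus $\nu$ vanishes near every point $x$ with $\nu(\{x\})<C^{-n}$. So $\nu$ has finite support, and $\nabla u_j\to\nabla u$ almost everywhere. It follows that $S(\nabla u_j)\wto S(\nabla u)$ in $L^{n/(n-1)}$, and that $u$ solves $(P_H)$.

\medskip\noindent
{\bf Step 3.} {\it The lost energy.} Let $D(w_j)\to d$ and $V(w_j)\to\ell$. By the Brezis--Lieb lemma \cite{BL}, $D(u_j)\to D(u)+d$. Therefore
\[
n^{-n/2}\int_\Omega S(\nabla u_j):\nabla w_j=D(u_j)-n^{-n/2}\int_\Omega S(\nabla u_j):\nabla u\to d .
\]
From $\langle E_H'(u_j),w_j\rangle\to0$ and Lemma \ref{weak} we get
\[
d=(n+1)H\ell,\qquad c=E_H(u)+d-nH\ell=E_H(u)+H\ell .
\]
If $d=0$, the convergence is strong. Otherwise $\ell>0$, and \eqref{iso} gives $\I(\ell)\le(n+1)H\ell$. This means $\ell\ge\omega_{n+1}H^{-n-1}$, that is, $H\ell\ge\beta_H$.
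\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u_0$ and $\rho_0$ be given by Lemma \ref{small}. The trace of $u_0$ is not constant, so $\nabla u_0$ has a Lebesgue point where it does not vanish. By Lemma \ref{neck}, Proposition \ref{insert} applies to $u=u_0$ with $\Gamma>0$. By \eqref{ins} and \eqref{beta}, for small $r$,
\[
\sup_{s\ge0}E_H(u_{r,s})\le E_H(u_0)+\beta_H+3HCr^4-\big(\Gamma+o(1)\big)r^3<E_H(u_0)+\beta_H .
\]
Since $u_{r,0}\to u_0$, we can fix $r$ so small that the same strict bound holds on the segment from $u_0$ to $u_{r,0}$. By \eqref{ins}, there is $s_1>0$ with $E_H(u_{r,s_1})<E_H(u_0)$. Consider the path
\[
\gamma(t)=\begin{cases}(1-2t)u_0+2t\,u_{r,0}&\text{if }0\le t\le\frac12,\\ u_{r,(2t-1)s_1}&\text{if }\frac12\le t\le1.\end{cases}
\]
It shows that the mountain pass level $c$ between $u_0$ and $u_{r,s_1}$ satisfies
\[
E_H(u_0)\le c<E_H(u_0)+\beta_H .
\]

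Take the sequence given by Lemma \ref{mp}, and let $u_1$ be the solution given by Proposition \ref{PS}. If the convergence is not strong, then $E_H(u_1)\le c-\beta_H<E_H(u_0)$. If it is strong, then $E_H(u_1)=c$, and either $c>E_H(u_0)$ or $\|u_1-u_0\|=\rho_0$. In every case $u_1\ne u_0$ and $E_H(u_1)<E_H(u_0)+\beta_H$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s4}
The following lemma, in the spirit of Lions \cite{L}, says that volume lost in a weak limit costs at least the area of the corresponding sphere.

\begin{lemma}\label{loss}
If $u_j\wto u$ in $g+X$ and $V(u_j)\to V(u)+\ell$, then $\liminf D(u_j)\ge D(u)+\I(\ell)$.
\end{lemma}
\begin{proof}
Let $w_j=u_j-u$. By Lemma \ref{weak}(ii), $V(w_j)\to\ell$. Pass to a subsequence which realizes the lower limit and along which
\[
n^{-n/2}|\nabla w_j|^ndx\wto\nu,\qquad n^{-n/2}|\nabla u_j|^ndx\wto\widetilde\nu\qquad\text{on }\overline\Omega .
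\]
Given $\varepsilon>0$, choose finitely many smooth $\zeta_k\ge0$, with supports of diameter less than $\varepsilon$, such that $\sum\zeta_k^{n+1}=1$ on $\overline\Omega$. By Lemma \ref{weak}(iii), $V(w_j)=\sum_kV(\zeta_kw_j)$, and
\[
|\ell|\le\gamma_n\sum_k\nu(\supp\zeta_k)^{1/n}\int\zeta_k^{n+1}d\nu\le\gamma_n\int\nu(B_\varepsilon(x))^{1/n}d\nu(x).
\]
Letting $\varepsilon\to0$, we find $|\ell|\le\gamma_n\sum_x\nu(\{x\})^{(n+1)/n}$. Hence $\I(\ell)\le\sum_x\nu(\{x\})$.

By Minkowski's inequality, $\widetilde\nu$ and $\nu$ give the same mass to each point. By lower semicontinuity, $\widetilde\nu\ge n^{-n/2}|\nabla u|^ndx$. So the total mass of $\widetilde\nu$ is at least $D(u)+\I(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The constraint set is not empty, by Proposition \ref{insert}. A minimizing sequence is bounded, so we may assume that $u_j\wto u$. Put $\ell=K-V(u)$. Lemma \ref{loss} gives $m(K)\ge D(u)+\I(\ell)$.

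Suppose that $\ell\ne0$. Since $u$ is not constant, Lemma \ref{neck} and Proposition \ref{insert} provide maps $u_{r,\ell}$ of volume $K$ and a number $\Gamma>0$ with
\[
D(u_{r,\ell})\le D(u)+\I(\ell)+O(r^4)-\big(\Gamma+o(1)\big)r^3 .
\]
For small $r$ this is less than $m(K)$, which is impossible. Hence $\ell=0$, and $u$ is a minimizer. Finally $D(u_j)\to D(u)$, so the convergence is strong by uniform convexity.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{s5}
In this section $n\ge10^6$, $g(x)=x_1e_1$ and $A=\nabla g=e_1\otimes e_1$. We use repeatedly that $\omega_{k+1}\le2\omega_k$.

We begin with a pointwise inequality. Let $F$ be a matrix with singular values $\lambda_1\ge\dots\ge\lambda_n\ge0$, and put $J(F)=|N(F)|=\lambda_1\cdots\lambda_n$. Define
\[
\mathcal G=\big\{F:\ \lambda_1>\tfrac12,\ \ J(F)\ge(\lambda_1/4)^n\big\}.
\]
Note that $J>8^{-n}$ on $\mathcal G$, and that $A\notin\mathcal G$.

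\begin{lemma}\label{point}
Let $P(F)=|F|^n-1-n(F_{11}-1)$. Then
\[
P(F)-n^{n/2}J(F)\ge\frac n5\,|F-A|_{\rm op}^2-61\,n\,J(F)^{2/n}\,\mathbf 1_{\mathcal G}(F).
\]
\end{lemma}
\begin{proof}
Write $q=|F-A|_{\rm op}$, so that $q\le\lambda_1+1$. Since $|F|^n\ge n^{n/2}J$, we always have
\begin{equation}\label{triv}
P-n^{n/2}J\ge n-1-n\lambda_1 .
\end{equation}
If $\lambda_1\le\frac12$, the right side of \eqref{triv} is at least $\frac n2-1\ge\frac n5\cdot\frac94\ge\frac n5q^2$.

If $F\in\mathcal G$, it is at least $-2n\lambda_1^2\ge-32nJ^{2/n}$. Also $q\le3\lambda_1\le12J^{1/n}$. The claim follows, because $32+\frac{144}5<61$.

There remains the case $J<(\lambda_1/4)^n$. By convexity $|F|^n\ge1+\frac n2(|F|^2-1)$, and this gives $P\ge\frac n2|F-A|^2\ge\frac n2q^2$. So it suffices to show that $n^{n/2}J\le P/2$. Let $y=(|F|^2-F_{11}^2)^{1/2}$. Then
\[
\sum_{i\ge2}\lambda_i^2\le y^2,\qquad P\ge|F|^n-|F_{11}|^n\ge|F|^{n-2}y^2 .
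\]
If $y^2\le|F|^2/2$, the arithmetic-geometric mean inequality gives
\[
n^{n/2}J\le n^{n/2}|F|\Big(\frac{y^2}{n-1}\Big)^{\frac{n-1}2}\le\sqrt{3n}\;2^{-\frac{n-3}2}|F|^{n-2}y^2\le\frac P2 .
\]
If $y^2>|F|^2/2$, then $P\ge|F|^n/2$, and we may assume that $J>0$. The numbers $t_i=\lambda_i^2J^{-2/n}$ have product $1$, and $t_1>16$. Hence
\[
|F|^2J^{-2/n}=n+\sum_i(t_i-1-\log t_i)\ge n+12 .
\]
It follows that $|F|^n\ge(1+12/n)^{n/2}n^{n/2}J\ge7n^{n/2}J$, and again $n^{n/2}J\le P/2$.
\end{proof}

The next lemma bounds the area of the image in balls, outside an exceptional set controlled by the isoperimetric deficit.

\begin{lemma}\label{growth}
Let $u=g+v$ with $v\in C_c^\infty(\Omega,\R^{n+1})$, and let $\mu$ be as in Lemma \ref{deg}. Put
\[
\delta=\mu(\R^{n+1})-\I(V(u)),\qquad Z=\big\{p:\ \mu(B_\sigma(p))>\omega_n(4\sigma)^n\text{ for some }\sigma>0\big\}.
\]
Then $\delta\ge0$ and $\mu(Z)\le2(n+1)\delta$.
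\end{lemma}
\begin{proof}
We may assume that $V(u)\ne0$. Take $\theta$ from Lemma \ref{deg}, and change its sign if necessary so that $\int\theta=|V(u)|$. The sets $E_k=\{\theta\ge k\}$, $k\ge1$, decrease. They satisfy $|V(u)|\le\sum|E_k|$ and, by the coarea formula, $\sum\Per(E_k;\cdot)\le\mu$. Since $\I$ is concave on $[0,\infty)$ and $|E_k|\le|E_1|$,
\[
\I(V(u))\le\I(|E_1|)+\I'(|E_1|)\sum_{k\ge2}|E_k|\le\I(|E_1|)+\frac n{n+1}\sum_{k\ge2}\I(|E_k|).
\]
Let $U$ be a finite union of open balls with radii $r_i$. Apply the isoperimetric inequality to $E_1\cup U$ and to the sets $E_k$, $k\ge2$. We obtain
\[
\I(V(u))\le\mu(\R^{n+1}\setminus U)+(n+1)\omega_{n+1}\sum_ir_i^n+\frac n{n+1}\,\mu(U).
\]
Therefore
\begin{equation}\label{union}
\mu(U)\le(n+1)\delta+2(n+1)^2\omega_n\sum_ir_i^n .
\end{equation}
The choice $U=\varnothing$ gives $\delta\ge0$.

The set $Z$ is open. Let $Z'\subset Z$ be compact. By Vitali's covering lemma, there are finitely many disjoint balls $B_{\sigma_i}(p_i)$ with $\mu(B_{\sigma_i}(p_i))>\omega_n(4\sigma_i)^n$ and $Z'\subset U:=\bigcup B_{3\sigma_i}(p_i)$. For this $U$, the last term of \eqref{union} is at most $2(n+1)^2(3/4)^n\mu(U)\le\mu(U)/2$. Hence $\mu(Z')\le2(n+1)\delta$, and the lemma follows.
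\end{proof}

The factor $n^2$ comes from the following capacity estimate in a slab. We prove it by Maz'ya's level set method \cite{M}.

\begin{lemma}\label{slab}
Let $\sigma>0$ and $\Sigma=(a,a+\sigma)\times\R^{n-1}$. Let $\rho\ge0$ be a Lipschitz function with bounded support such that $|\Sigma\cap\{\rho\ge\sigma\}|\ge\omega_nr^n$, where $r>0$. Then
\[
\int_{\Sigma\cap\{\sigma/2<\rho\le\sigma\}}|\nabla\rho|^2\ge\frac{n^2\omega_n\sigma^2r^{n-2}}{80\,(1+r/\sigma)^2}.
\]
\end{lemma}
\begin{proof}
By scaling and translation we may take $\sigma=1$ and $a=0$.

Let $E\subset\Sigma$ be a bounded set of finite perimeter, and let $h(t)$ be the $(n-1)$-dimensional measure of its section at $x_1=t$. The function $h$ has mean $|E|$ on $(0,1)$, and its variation is at most $\Per(E;\Sigma)$. So $h\le|E|+\Per(E;\Sigma)$ almost everywhere. The isoperimetric inequality in the sections gives
\[
(n-1)\,\omega_{n-1}^{1/(n-1)}\int_0^1h^{\frac{n-2}{n-1}}\,dt\le\Per(E;\Sigma).
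\]
Write $|E|=\omega_n\varrho^n$ and $\Per(E;\Sigma)=\omega_np$. Combining the two estimates, we get
\[
\frac n2\,\varrho^n\le(n-1)\,4^{-\frac1{n-1}}\varrho^n\le p\,\max\{\varrho^n,p\}^{\frac1{n-1}} .
\]
If $p\ge\varrho^n$, then $p\ge\frac n4\varrho^{n-1}$. Otherwise $p\ge\frac n2\varrho^{\,n-1-1/(n-1)}$. In both cases
\[
\Per(E;\Sigma)\ge\Phi(|E|),\qquad\text{where }\Phi(\omega_n\varrho^n):=\frac{n\omega_n\varrho^{n-1}}{4(1+\varrho)} .
\]

Now put $f(s)=|\Sigma\cap\{\rho>s\}|$ and $k(s)=\int_{\Sigma\cap\{\rho>s\}}|\nabla\rho|^2$. Both functions are nonincreasing, and $f(s)\ge\omega_nr^n$ for $s<1$. The coarea formula and the Cauchy--Schwarz inequality give, for almost every $s>0$,
\[
\Phi(f(s))^2\le\Per(\{\rho>s\};\Sigma)^2\le|f'(s)|\,|k'(s)| .
\]
Divide by $\Phi(f(s))^2$, take square roots and integrate over $(\frac12,1)$. This yields
\[
\frac14\le\big(k(\tfrac12)-k(1)\big)\int_{\omega_nr^n}^\infty\frac{dt}{\Phi(t)^2}.
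\]
Finally, $1+\varrho\le(1+r)\varrho/r$ for $\varrho\ge r$. Hence
\[
\int_{\omega_nr^n}^\infty\frac{dt}{\Phi(t)^2}=\frac{16}{n\omega_n}\int_r^\infty\frac{(1+\varrho)^2}{\varrho^{n-1}}\,d\varrho\le\frac{16(1+r)^2r^{2-n}}{n(n-4)\omega_n}\le\frac{20(1+r)^2r^{2-n}}{n^2\omega_n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Both sides of the inequality in (i) are continuous on $g+X$. To prove it, we may therefore take $u=g+v$ with $v\in C_c^\infty(\Omega,\R^{n+1})$. Let $\mu$, $\delta$ and $Z$ be as in Lemma \ref{growth}, and put
\[
J=J(\nabla u),\qquad G=\{x:\nabla u(x)\in\mathcal G\},\qquad\rho=|v|,\qquad Q=\int_\Omega|\nabla v|_{\rm op}^2 .
\]
Since $\int_\Omega\partial_1v^1=0$, integrating Lemma \ref{point} gives
\begin{equation}\label{main}
\int_\Omega|\nabla u|^n-|\Omega|-n^{n/2}\I(V(u))\ge n^{n/2}\delta+\frac n5\,Q-61\,n\int_GJ^{2/n}.
\end{equation}

\medskip\noindent
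{\bf Step 1.} {\it The exceptional part of $G$.} On $G$ we have $J^{2/n}\le8^nJ$. By Lemma \ref{growth},
\begin{equation}\label{bad}
\int_{G\cap u^{-1}(Z)}J^{2/n}\le8^n\mu(Z)\le2(n+1)8^n\delta .
\end{equation}

\medskip\noindent
{\bf Step 2.} {\it The rest of $G$.} For $j,k\in\mathbb Z$ and $\sigma=2^j$, define
\[
\Sigma_{j,k}=\{k\sigma<x_1<(k+1)\sigma\},\qquad G_{j,k}=\{x\in G\cap\Sigma_{j,k}:\ u(x)\notin Z,\ \sigma\le\rho(x)<2\sigma\}.
\]
Almost everywhere on $\{\rho=0\}$ we have $\nabla u=A\notin\mathcal G$. So the sets $G_{j,k}$ cover $G\setminus u^{-1}(Z)$ up to a null set.

Suppose that $|G_{j,k}|=\omega_nr^n>0$, and fix $\bar x\in G_{j,k}$. For $x\in G_{j,k}$,
\[
|u(x)-u(\bar x)|\le|x_1-\bar x_1|+\rho(x)+\rho(\bar x)<5\sigma .
\]
Since $u(\bar x)\notin Z$, it follows that
\[
8^{-n}\omega_nr^n\le\int_{G_{j,k}}J\le\mu\big(B_{5\sigma}(u(\bar x))\big)\le\omega_n(20\sigma)^n .
\]
In particular $r\le160\sigma$. By H\"older's inequality and Lemma \ref{slab},
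\[
\int_{G_{j,k}}J^{2/n}\le400\,\omega_n\sigma^2r^{n-2}\le\frac{400\cdot80\cdot161^2}{n^2}\int_{\Sigma_{j,k}\cap\{\sigma/2<\rho\le\sigma\}}|\nabla\rho|^2 .
\]
The domains of integration on the right are pairwise disjoint, and $|\nabla\rho|\le|\nabla v|_{\rm op}$. Summing over $j$ and $k$, we get
\begin{equation}\label{good}
\int_{G\setminus u^{-1}(Z)}J^{2/n}\le\frac{10^9}{n^2}\,Q .
\end{equation}

\medskip\noindent
{\bf Step 3.} {\it Proof of (i).} For $n\ge10^6$ we have
\[
122\,n(n+1)8^n\le n^{n/2},\qquad\frac{61\cdot10^9}{n}\le\frac n{10}.
\]
By \eqref{bad} and \eqref{good}, the right side of \eqref{main} is at least $nQ/10$. Since $|\nabla v|^2\le n|\nabla v|_{\rm op}^2$, assertion (i) follows.

\medskip\noindent
{\bf Step 4.} {\it Proof of (ii).} By (i), $m(K)\ge D(g)+\I(K)$. For the opposite inequality, apply Proposition \ref{insert} to $g$ with any flattening of $A$ and with $s=K$, and let $r\to0$. By (i) again, a minimizer must equal $g$. Since $V(g)=0$, this forces $K=0$.

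\medskip\noindent
{\bf Step 5.} {\it Proof of (iii).} Let $u=(u^1,u')$ be a solution, where $u'$ denotes the last $n$ components. If $u'=0$, then $N(u)=0$. So $u$ is a critical point of the strictly convex functional $D$ on $g+X$, and $u=g$.

Assume that $u'\ne0$. For $s>0$, the map $u_s=(u^1,s^{1/n}u')$ belongs to $g+X$, and $V(u_s)=sV(u)$. The function $\psi(s)=E_H(u_s)$ has derivative
\[
\psi'(s)=n^{-n/2}\int_\Omega\big(s^{-2/n}|\nabla u^1|^2+|\nabla u'|^2\big)^{\frac n2-1}|\nabla u'|^2-nHV(u),
\]
which is nonincreasing. Since $u$ is a critical point, $\psi'(1)=0$. Hence $V(u)>0$, and $\psi$ attains its maximum at $s=1$.

Choose $s$ so that $sV(u)$ is the maximum point in \eqref{beta}. As $u_s\ne g$, assertion (i) gives
\[
E_H(u)\ge E_H(u_s)>D(g)+\I(V(u_s))-nHV(u_s)=E_H(g)+\beta_H.\qedhere
\]
\end{proof}

\end{document}
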